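\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CI}{\mathcal I}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathit{id}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Stability of Symplectically Degenerate Maxima}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37J25, 37J40, 53D22}

\begin{abstract}
We determine how stable a symplectically degenerate maximum of a smooth
symplectic map must be. In every dimension, an orbit starting at distance
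$r$ from such a point stays near it for longer than any power of $1/r$. No
finite order condition is imposed on the maximum. In dimensions four and
higher this is optimal, and Lyapunov stability can fail. We also show that a
symplectically degenerate maximum forces the differential of the $k$-th
iterate to grow at least as $k^{1-\eps}$ for every $\eps>0$, on any
symplectic manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Lagrange--Dirichlet theorem, a strict extremum of an autonomous
Hamiltonian is a stable equilibrium. The counterpart of such an equilibrium
for a symplectic map with unipotent linear part is a strict extremum of the
generating function. Since the generating function is not conserved,
stability is no longer automatic. In the plane, the stability problem for
unipotent fixed points goes back to Levi-Civita, \cite{LC}, and Sim\'o,
\cite{Si}, proved that for analytic area-preserving maps a strict extremum
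is stable; see also \cite{AE}.

We solve this problem for $C^\infty$ maps in dimensions four and higher. The
fixed points in question are known in symplectic topology as
\emph{symplectically degenerate maxima}. They are the main difficulty in the
proofs of the Conley conjecture by Hingston, \cite{Hi}, and Ginzburg,
\cite{Gi}. By \cite[Theorem 1.17]{BSWX}, one such point forces a Hamiltonian
diffeomorphism of any closed symplectic manifold to have infinitely many
periodic points. These theorems do not describe the orbits near the point.

\subsection{Principal results}
Let $\varphi$ be a $C^\infty$ symplectic map defined near a fixed point
$0\in\R^{2n}$. For a small neighborhood $U$ of $0$, the \emph{exit time} of
$z\in U$ is
$$
\tau_U(z)=\inf\{\,|k| : k\in\Z,\ \varphi^k(z)\notin U\,\}.
$$
Symplectically degenerate maxima are defined in Section \ref{sec:sdm}. Our
first theorem is the following.

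\begin{Theorem}
\label{thm:stable}
Let $0$ be a symplectically degenerate maximum of $\varphi$. Then, for every
neighborhood $U$ of $0$ and every $N$, we have $\tau_U(z)\geq |z|^{-N}$ for
all $z\neq 0$ sufficiently close to $0$.
\end{Theorem}

The proof shows that the generating function is almost conserved for this
length of time; see \eqref{eq:F-stable}. No better general bound exists.

\begin{Theorem}
\label{thm:unstable}
Let $n\geq 2$ and let $\nu$ be any function with $\nu(r)\to\infty$ as
$r\to 0$. There exist a $C^\infty$ symplectic map $\varphi$ with a
symplectically degenerate maximum at $0\in\R^{2n}$, a neighborhood $U$ of
$0$, and non-zero points $z_j\to 0$ such that
$$
\tau_U(z_j)\leq |z_j|^{-\nu(|z_j|)}.
$$
In particular, a symplectically degenerate maximum need not be Lyapunov
stable.
\end{Theorem}

The next result concerns growth. For a diffeomorphism $\varphi$ of a closed
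manifold, set $\Gamma_k(\varphi)=\max\|d\varphi^k\|$. Polterovich,
\cite{Po}, bounded $\Gamma_k$ from below for non-trivial Hamiltonian
diffeomorphisms of manifolds with $\pi_2=0$. His bound depends on a filling
function of the universal covering, and for a torus of dimension four or
higher it is of order $\sqrt{k}$. A symplectically degenerate maximum gives
an almost linear bound, whatever the ambient manifold.

\begin{Theorem}
\label{thm:growth}
Let $0$ be a symplectically degenerate maximum of $\varphi$, let $U$ be a
neighborhood of $0$, and let $\eps>0$. For every sufficiently large $k$ there
is a point $z\in U$ with $\tau_U(z)>k$ and
$\|d\varphi^k_z\|\geq k^{1-\eps}$.
\end{Theorem}

The exponent cannot exceed one, as the integrable example in Section
\ref{sec:model} shows.

\begin{Corollary}
\label{cor:growth}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed symplectically
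aspherical manifold. Assume that its contractible fixed points are isolated
and have zero mean index. Then $\Gamma_k(\varphi)\geq k^{1-\eps}$ for every
$\eps>0$ and all large $k$.
\end{Corollary}

\begin{Remark}
Two related problems are \emph{not} settled here. We do not prove linear
growth of $\Gamma_k$ for all non-trivial Hamiltonian diffeomorphisms of
aspherical manifolds. Nor do we prove that periodic orbits accumulate at a
symplectically degenerate maximum, which is known in dimension two by the
work of Yan, \cite{Ya}.
\end{Remark}

\subsection{Methods}
There are two classical ways to approximate a symplectic map by an autonomous
flow. The first is formal. A unipotent germ has the same Taylor series as the
time-one map of a Hamiltonian flow; see, e.g., \cite{Mo}. The error is
$O(|z|^N)$, and this proves Theorem \ref{thm:stable} when the generating
function $F$ satisfies $|F|\geq c|z|^d$ for some $d$. The second is averaging
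for maps close to the identity, \cite{BG,Ne}, where the error is controlled by
a norm of $\varphi-\id$ on a whole neighborhood. Neither estimate suffices for
a general smooth maximum. The function $F$ can be flat along some curves and
of low order in other directions, so the error may be much larger than the
value of $F$.

We construct a flow for which the error at each point $z$ is
$O(|\varphi(z)-z|^N)$. This is done by successive approximation, with the
maximal ideal replaced by the ideal generated by the partial derivatives of
$F$ (Proposition \ref{prop:flow}). The step uses only unipotency. The maximum
enters through Glaeser's inequality $|\nabla F|^2\leq C|F|$, \cite{Gl}, which
makes the error $O(|F|^N)$. Theorem \ref{thm:stable} follows.

For Theorem \ref{thm:growth} we use the principle of \cite{Po} that a
difference of actions forces growth of the differential. Here the difference
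comes from a virial identity on the sublevel sets of the approximating
Hamiltonian. The examples in Theorem \ref{thm:unstable} are built with
Herman's synchronization mechanism, as developed by Marco and Sauzin,
\cite{MS}. Unstable smooth examples at non-degenerate elliptic points were
constructed by Douady, \cite{Do}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the definitions and the formulas we need for
generating functions. In Section \ref{sec:proofs} we state Proposition
\ref{prop:flow} and deduce Theorems \ref{thm:stable} and \ref{thm:growth} from
it. The proposition is proved in Section \ref{sec:flow}, and Theorem
\ref{thm:unstable} in Section \ref{sec:unstable}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and conventions}
All maps and functions are $C^\infty$ unless stated otherwise. We write
$z=(x,y)\in\R^n\times\R^n$ and set $J(x,y)=(-y,x)$ and $P(x,y)=(x,0)$. The
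Hamiltonian vector field of $H$ is $J\nabla H$, and its flow is $\psi_H^t$.
Matrices are measured in the operator norm. The letters $c$ and $C$ denote
positive constants which may change from line to line.

\subsection{Generating functions}
Let $\varphi$ be a symplectic germ fixing $0$, with $d\varphi_0$ close to the
identity, and write $\varphi(x,y)=(\bar x,\bar y)$. The \emph{generating
function} of $\varphi$ is the germ $F$ determined by $F(0)=0$ and
\begin{equation}
\label{eq:gf}
\varphi(z)-z=J\nabla F(w),\qquad w=(\bar x,y)=z+PJ\nabla F(w).
\end{equation}
Its critical points are the fixed points of $\varphi$. The \emph{action
function}
\begin{equation}
\label{eq:action}
a_\varphi(z)=\langle y,\bar x-x\rangle+F(w)
\end{equation}
vanishes at $0$ and satisfies $da_\varphi=\varphi^*\lambda-\lambda$, where
$\lambda=\sum y_i\,dx_i$.

Now let $H$ be a germ with
\begin{equation}
\label{eq:small}
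H(0)=0,\qquad \nabla H(0)=0,\qquad \|d^2H_0\|<1/2 .
\end{equation}
For $w=(\bar x,y_0)$ near $0$ there is a unique small orbit
$\gamma_w(t)=(x(t),y(t))$, $t\in[0,1]$, of $H$ with $y(0)=y_0$ and
$x(1)=\bar x$. Indeed, the integral form of this boundary value problem is a
contraction in the sup-norm. Set
\begin{equation}
\label{eq:Phi}
\Phi(H)(w)=\int_0^1\Big(H(\gamma_w(t))
+\langle y(t)-y_0,\dot x(t)\rangle\Big)\,dt .
\end{equation}
Along an orbit, the first variation of this integral with respect to the path
is
$$
\langle y(1)-y(0),\delta \bar x\rangle-\langle x(1)-x(0),\delta y_0\rangle .
$$
This has two consequences. First, $\Phi(H)$ is the generating function of
$\psi_H^1$. Second, for a family $H_s$ with orbits $\gamma_w^s$,
\begin{equation}
\label{eq:variation}
\frac{d}{ds}\Phi(H_s)(w)=\int_0^1(\partial_sH_s)(\gamma^s_w(t))\,dt .
\end{equation}
Finally, \eqref{eq:action} and \eqref{eq:Phi} give
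\begin{equation}
\label{eq:flow-action}
a_{\psi^1_H}=\int_0^1\big(H-\langle y,\partial_yH\rangle\big)\circ\psi_H^t\,dt .
\end{equation}

\subsection{Symplectically degenerate maxima}
\label{sec:sdm}

\begin{Definition}
\label{def:sdm}
An isolated fixed point of a symplectic map $\varphi$ is a
\emph{symplectically degenerate maximum} if all eigenvalues of $d\varphi$ at
this point are equal to one, and there are Darboux charts centered at the
point, with $\|d\varphi_0-I\|$ arbitrarily small, in which the generating
function has a strict local maximum at $0$.
\end{Definition}

The proofs of the three theorems use only this definition, and they apply to
minima after a change of sign. The link with Floer theory is the following
fact from \cite[Sections 3.3 and 5]{Gi} and \cite[Section 5]{GG}: an isolated
contractible fixed point of a Hamiltonian diffeomorphism with zero mean index
and non-zero local Floer homology in degree $n$ satisfies Definition
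\ref{def:sdm}. On a closed symplectically aspherical manifold of dimension
$2n$, the Floer homology in degree $n$ is non-zero. Hence, if the contractible
fixed points are isolated, one of them has non-zero local Floer homology in
this degree. Corollary \ref{cor:growth} therefore follows from Theorem
\ref{thm:growth}.

\section{Proof of Theorems \ref{thm:stable} and \ref{thm:growth}}
\label{sec:proofs}

\subsection{An almost invariant function}
Let $\CI$ be the ideal generated by the partial derivatives of $F$ in the ring
of smooth germs at $0$. The main technical result of the paper is

\begin{Proposition}
\label{prop:flow}
There is a constant $\eps_0=\eps_0(n)\in(0,1/40]$ with the following property.
Let $\varphi$ be a symplectic germ fixing $0$ such that $d\varphi_0$ is
unipotent and the generating function $F$ satisfies $\|d^2F_0\|<\eps_0$. Then
for every $m\geq 3$ there is a germ $H$ satisfying \eqref{eq:small} such that
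\begin{itemize}
\item[(i)] $H\equiv F+\langle B\nabla F,\nabla F\rangle \bmod \CI^3$ for a
smooth matrix function $B$ with $\|B\|\leq 1$;
\item[(ii)] the partial derivatives of $H$ generate $\CI$, and $Jd^2H_0$ is
nilpotent;
\item[(iii)] $\Phi(H)\equiv F \bmod \CI^m$.
\end{itemize}
\end{Proposition}

In the proposition the fixed point need not be isolated, nor an extremum of
$F$. For the rest of this section, let $0$ be a symplectically degenerate
maximum, and fix a chart as in Definition \ref{def:sdm} with
$\|d^2F_0\|<\eps_0$.

\begin{Lemma}
\label{lemma:G}
For every integer $N\geq 2$ there is a function $G$ such that, on a small
closed ball $D$ centered at $0$,
\begin{itemize}
\item[(G1)] $0.9\,|F|\leq G\leq 1.1\,|F|$ and $|\nabla G|^2\leq CG$;
\item[(G2)] $0$ is the only critical point of $G$, and $d^2G_0$ is degenerate;
\item[(G3)] $|\varphi-\psi|+|a_\varphi-a_\psi|\leq CG^N$, where
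$\psi=\psi^1_{-G}$;
\item[(G4)] $|G\circ\varphi^{\pm1}-G|\leq CG^N$.
\end{itemize}
\end{Lemma}

\begin{proof}
Near $0$ we have $F\leq 0$ and $\|d^2F\|\leq\eps_0$. By Taylor's formula,
$$
0\geq F\big(z+\eps_0^{-1}\nabla F(z)\big)
\geq F(z)+\frac{|\nabla F(z)|^2}{2\eps_0}.
$$
This is Glaeser's inequality
\begin{equation}
\label{eq:glaeser}
|\nabla F|^2\leq 2\eps_0|F| .
\end{equation}
Take $H$ from Proposition \ref{prop:flow} with $m=2N+1$ and set $G=-H$. By
(i) and \eqref{eq:glaeser}, near $0$ we have
$|H-F|\leq 2|\nabla F|^2\leq |F|/10$. By (ii), $|\nabla G|$ and $|\nabla F|$
are comparable and $d^2G_0$ is degenerate. Since the fixed point is isolated,
(G1) and (G2) follow.

Let $\tilde F=\Phi(H)$. Given $z$ near $0$, let $w$ and $\tilde w$ be the
points assigned to $z$ by \eqref{eq:gf} for $\varphi$ and $\psi$,
respectively. Both $\nabla F$ and $\nabla\tilde F$ are $1/2$-Lipschitz near
$0$. As $|w-z|\leq|\nabla F(w)|$, we get $|\nabla F(w)|\leq 2|\nabla F(z)|$.
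Furthermore, $|w-\tilde w|\leq|\varphi(z)-\psi(z)|$, and so
$$
|\varphi(z)-\psi(z)|=|\nabla F(w)-\nabla\tilde F(\tilde w)|
\leq|\nabla(F-\tilde F)(w)|+\tfrac12|\varphi(z)-\psi(z)| .
$$
By (iii), $F-\tilde F$ and its partial derivatives lie in $\CI^{2N}$. Thus
$$
|\varphi(z)-\psi(z)|\leq C|\nabla F(z)|^{2N}\leq CG(z)^N .
$$
The same bound holds for
$|F(w)-\tilde F(\tilde w)|\leq|(F-\tilde F)(w)|+C|w-\tilde w|$, and then for
$|a_\varphi-a_\psi|$ by \eqref{eq:action}. This proves (G3).

Since $G\circ\psi=G$, we obtain $|G\circ\varphi-G|\leq CG^N$. In particular,
$G\leq 2\,G\circ\varphi$ near $0$. The estimate for $\varphi^{-1}$ follows by
substituting $\varphi^{-1}(z)$ for $z$.
\end{proof}

Set $\Omega_h=\{z\in D: G(z)<h\}$. These sets shrink to the origin as $h\to0$.
In particular, $\varphi^{\pm1}(\Omega_{2h})\subset D$ for small $h$. Induction
on $|k|$ using (G4) now shows that, for small $h$,
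\begin{equation}
\label{eq:drift}
\varphi^k(z)\in\Omega_{2h}\quad\text{and}\quad
|G(\varphi^k(z))-G(z)|\leq C|k|h^N
\end{equation}
whenever $z\in\Omega_h$ and $|k|\leq h^{2-N}$. Indeed, the accumulated error
is at most $Ch^2<h$.

\subsection{Proof of Theorem \ref{thm:stable}}
Apply Lemma \ref{lemma:G} with $N+3$ in place of $N$. Let $h$ be small and let
$z\in D$ satisfy $|F(z)|\leq h$. Then $G(z)\leq1.1\,h$. By \eqref{eq:drift},
applied to $\Omega_{2h}$, we have $G(\varphi^k(z))\leq1.2\,h$ for
$|k|\leq h^{-N}$. Using (G1) again,
\begin{equation}
\label{eq:F-stable}
\varphi^k(z)\in D\quad\text{and}\quad |F(\varphi^k(z))|\leq 2h
\qquad\text{for all } |k|\leq h^{-N}.
\end{equation}
For small $h$, the set $D\cap\{|F|\leq 2h\}$ is contained in $U$. Since
$|F(z)|\leq|z|$ near $0$, we may take $h=|z|$. \qed

\subsection{Proof of Theorem \ref{thm:growth}}
Fix $\delta>0$ with $(7n^2+15n)\delta<\eps$. Then fix an integer
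\begin{equation}
\label{eq:N}
N>7n(n+2)+1/\delta
\end{equation}
and let $G$ be given by Lemma \ref{lemma:G}. For large $k$, set
$$
h=k^{-\delta},\qquad h_0=h^{7n},\qquad \Lambda=h_0^{-n-2}.
$$
By \eqref{eq:N}, $\Lambda kh^N\to0$ as $k\to\infty$. Moreover, for any fixed
$C$ and large $k$, the estimate \eqref{eq:drift} applies on $\Omega_{Ch}$ to
all iterates of order at most $k$. The constants below do not depend on $k$.

\subsubsection{A virial identity}
Let $\ell=\langle y,\partial_yG\rangle-G$. For small $s>0$ put
$$
W(s)=\int_D(s-G)_+,\qquad E(s)=s^{-n-1}W(s).
$$
Then $W'(s)=\vol\Omega_s$. The function $(s-G)_+$ is Lipschitz and supported in
the interior of $D$, so integration by parts gives
$\int_{\Omega_s}\langle y,\partial_yG\rangle=nW(s)$. Also
$\int_{\Omega_s}G=sW'(s)-W(s)$. Therefore
\begin{equation}
\label{eq:virial}
\int_{\Omega_s}\ell=(n+1)W(s)-sW'(s)=-s^{n+2}E'(s).
\end{equation}

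Clearly $E(s)\leq Cs^{-n}$. On the other hand, by (G2) there are linear
coordinates $(z_1,z')\in\R\times\R^{2n-1}$ in which
$G\leq C(|z_1|^3+|z'|^2)$. Hence $\vol\Omega_s\geq cs^{n-1/6}$ and
$E(s)\geq cs^{-1/6}$. For large $k$, it follows that
$$
E(h_0)-E(h)\geq ch^{-7n/6}-Ch^{-n}\geq 1 .
$$
Define
$$
\rho(\sigma)=\int_{h_0}^h\mathbf 1_{\{\sigma<s\}}\,s^{-n-2}\,ds,
\qquad f=\rho\circ G .
$$
The function $\rho$ is $\Lambda$-Lipschitz with $0\leq\rho\leq\Lambda$, and $f$
vanishes outside $\Omega_h$. By \eqref{eq:flow-action}, $a_\psi$ is the average
of $\ell$ along the flow of $-G$. This flow preserves $f$ and the volume.
Thus, by \eqref{eq:virial},
\begin{equation}
\label{eq:mean-action}
\int f\,a_\psi=\int f\,\ell=E(h_0)-E(h)\geq1 .
\end{equation}

\subsubsection{An orbit with large action}
Let $0\leq j<k$. Since $\varphi$ preserves volume, \eqref{eq:drift} and (G3)
give
$$
\int_{\Omega_h} f\cdot(a_\varphi\circ\varphi^j)
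=\int_{\Omega_{2h}}(f\circ\varphi^{-j})\,a_\varphi
=\int f\,a_\psi+O(\Lambda kh^N).
$$
By \eqref{eq:mean-action}, this is at least $1/2$ for large $k$. Set
$A_k=\sum_{j=0}^{k-1}a_\varphi\circ\varphi^j$. Then $\int fA_k\geq k/2$, and so
there is a point $z_*\in\Omega_h$ with
\begin{equation}
\label{eq:large-action}
A_k(z_*)\geq ck/\Lambda .
\end{equation}

\subsubsection{From action to growth}
The set $\Omega_h$ is connected. Indeed, each of its components contains a
local minimum of $G$, and hence contains $0$ by (G2). Take a cubical grid of
side $\sqrt h$. At most $Ch^{-n}$ of its closed cubes meet $\Omega_h$. Their
union is connected and, by (G1) and Taylor's formula, lies in $\Omega_{Ch}$.
Hence $0$ and $z_*$ are joined in $\Omega_{Ch}$ by a polygonal path $\gamma$ of
length at most $Ch^{-n}$.

By \eqref{eq:drift}, we have $\tau_U>k$ on $\gamma$ for large $k$. Moreover,
$A_k(0)=0$ and $dA_k=(\varphi^k)^*\lambda-\lambda$ near $\gamma$. A symplectic
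matrix has norm at least one, so
$$
A_k(z_*)\leq Ch^{-n}\max_\gamma\|d\varphi^k\| .
$$
Together with \eqref{eq:large-action}, this yields
$$
\max_\gamma\|d\varphi^k\|\geq ck\,h^{n}/\Lambda
=c\,k^{1-(7n^2+15n)\delta}\geq k^{1-\eps}
$$
for all large $k$. \qed

\section{Proof of Proposition \ref{prop:flow}}
\label{sec:flow}

We solve the equation $\Phi(H)=F$ modulo increasing powers of $\CI$. The first
step is non-linear and reduces to a matrix equation. The later steps are
linear, and they are solvable because $d\varphi_0$ is unipotent.

Congruences for vectors and matrices are understood entrywise. If a function
depends on parameters $s,t\in[0,1]$, membership in $\CI^m$ means that it is a
combination of monomials of degree $m$ in the components of $\nabla F$, with
coefficients smooth on the product of $[0,1]^2$ and a neighborhood of $0$. This
property is preserved by differentiation and integration in the parameters.
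Differentiation in the space variables maps $\CI^m$ to $\CI^{m-1}$.

\subsection{Expansion of the orbits}
Let $S$ be a symmetric matrix with $\|S\|<1/2$. The linear problem
\begin{equation}
\label{eq:linear}
\dot\xi=J(u+S\xi),\qquad \xi_y(0)=0,\qquad \xi_x(1)=0
\end{equation}
for $\xi=(\xi_x,\xi_y)$ has a unique solution $\xi(t)=M_t(S)u$. The matrix
$M_t(S)$ is smooth in $(t,S)$, and the integral form of \eqref{eq:linear} gives
$\|M_t(S)\|\leq(1-\|S\|)^{-1}$. Define a symmetric matrix $Q(S)$ by
$$
\langle Q(S)u,u\rangle=\int_0^1\Big(\langle u,\xi\rangle
+\tfrac12\langle S\xi,\xi\rangle+\langle\xi_y,\dot\xi_x\rangle\Big)\,dt,
\qquad \xi=M_t(S)u .
$$
For $S=0$ we have $\xi=((1-t)u_y,\,tu_x)$ and
$\langle Q(0)u,u\rangle=\frac12\langle u_x,u_y\rangle$. Thus $\|Q(0)\|=1/4$.

\begin{Lemma}
\label{lemma:expansion}
Let $H$ satisfy \eqref{eq:small} and $\nabla H\equiv0\bmod\CI$. Then, as
functions of $w$,
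\begin{align}
\gamma_w(t)-w&\equiv M_t(d^2H)\nabla H \mod \CI^2, \label{eq:exp1}\\
\Phi(H)&\equiv H+\langle Q(d^2H)\nabla H,\nabla H\rangle \mod \CI^3 .
\label{eq:exp2}
\end{align}
The same holds for smooth families $H_s$.
\end{Lemma}

\begin{proof}
Regard $u\in\R^{2n}$ as a variable independent of $w$, and consider the problem
$$
\dot\xi=J\big(u+\nabla H(w+\xi)-\nabla H(w)\big),
\qquad \xi_y(0)=0,\qquad \xi_x(1)=0 .
$$
By the implicit function theorem, it has a unique small solution $\xi(t,w,u)$
for small $(w,u)$, and this solution is smooth in all variables. It vanishes
for $u=0$. Its derivative in $u$ at $u=0$ is $M_t(d^2H_w)$. By Taylor's formula,
$$
\xi(t,w,u)=M_t(d^2H_w)u+\sum_{i,j}u_iu_j\,r_{ij}(t,w,u)
$$
with smooth $r_{ij}$. For $u=\nabla H(w)$ we have $\xi=\gamma_w-w$, which proves
\eqref{eq:exp1}. With this $\xi$, the integrand in \eqref{eq:Phi} is
$H(w+\xi)+\langle\xi_y,\dot\xi_x\rangle$. Expanding $H(w+\xi)$ to second order
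and using \eqref{eq:exp1}, we obtain \eqref{eq:exp2}. The argument is unchanged
in the presence of a parameter $s$.
\end{proof}

\subsection{The case $m=3$}
Consider the equation
\begin{equation}
\label{eq:matrix}
B+(I+2SB)^{T}\,Q(S+2SBS)\,(I+2SB)=0
\end{equation}
for symmetric matrices $S$ and $B$. When $S=0$, it reads $B+Q(0)=0$. By the
implicit function theorem, there is a constant $\eps_0\in(0,1/40]$, depending
only on $n$, such that \eqref{eq:matrix} has a smooth solution $B(S)$ for
$\|S\|<\eps_0$ with $\|B(S)\|\leq1$.

Let $v=\nabla F$, $S=d^2F$ and $B=B(S)$, all viewed as functions near $0$. Set
$$
H=F+\langle Bv,v\rangle .
$$
Differentiating, we find
\begin{equation}
\label{eq:derivatives}
\nabla H\equiv(I+2SB)v \mod\CI^2,\qquad d^2H\equiv S+2SBS\mod\CI .
\end{equation}
In particular, $H$ satisfies \eqref{eq:small}. By \eqref{eq:exp2},
\eqref{eq:matrix} and \eqref{eq:derivatives}, $\Phi(H)\equiv F\bmod\CI^3$. This
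proves (i) and (iii) for $m=3$.

By \eqref{eq:derivatives}, $\nabla H$ is obtained from $v$ by multiplication by
a smooth matrix which is invertible at $0$. Hence the components of $\nabla H$
generate $\CI$. Next, elements of $\CI^3$ vanish to third order at $0$. Thus
$\Phi(H)$ and $F$ have the same Hessian at $0$, and
$\exp(Jd^2H_0)=d\varphi_0$. As $d\varphi_0$ is unipotent, the eigenvalues of
$Jd^2H_0$ lie in $2\pi i\Z$. They have modulus less than $1/2$, so they vanish.
This proves (ii).

\subsection{The inductive step}
Assume that $H$ satisfies \eqref{eq:small} and (i)--(iii) for some $m\geq3$. We
will find $R\in\CI^m$ such that
\begin{equation}
\label{eq:goal}
\Phi(H+R)\equiv F\mod\CI^{m+1}.
\end{equation}
For any $R\in\CI^m$ we have
\begin{equation}
\label{eq:R}
\nabla R\equiv0\mod\CI^2,\qquad d^2R\equiv0\mod\CI .
\end{equation}
Hence $H+R$ still satisfies \eqref{eq:small}, (i) and (ii), and \eqref{eq:goal}
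will complete the induction.

Write $u=\nabla H$, and let $\mathcal P_m$ be the space of homogeneous
polynomials of degree $m$ on $\R^{2n}$. By (ii), the elements of $\CI^m$ are
exactly the germs $w\mapsto p_w(u(w))$, where $p_w\in\mathcal P_m$ depends
smoothly on $w$. This representation need not be unique. Choose one for the
error:
$$
F(w)-\Phi(H)(w)=e_w(u(w)).
$$
We look for $R$ in the form $R(w)=p_w(u(w))$.

Let $\gamma^s_w$ be the orbits of $H+sR$. By \eqref{eq:exp1} and \eqref{eq:R},
$$
\gamma_w^s(t)-w\equiv M_t(d^2H_w)u(w)\mod\CI^2 .
$$
Consequently,
$$
u(\gamma^s_w(t))\equiv N_t(w)u(w)\mod\CI^2,
\quad\text{where}\quad N_t(w)=I+d^2H_w\,M_t(d^2H_w).
$$
The coefficients of $p_{\gamma^s_w(t)}$ and $p_w$ agree modulo $\CI$. Therefore
$R(\gamma_w^s(t))\equiv p_w(N_t(w)u(w))$ modulo $\CI^{m+1}$. Integrating
\eqref{eq:variation} over $s\in[0,1]$, we obtain
\begin{equation}
\label{eq:linearized}
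\Phi(H+R)(w)-\Phi(H)(w)\equiv(L_wp_w)(u(w))\mod\CI^{m+1},
\end{equation}
where $L_w\colon\mathcal P_m\to\mathcal P_m$ is given by
$$
L_wp=\int_0^1p\circ N_t(w)\,dt .
$$

We claim that $L_0$ is invertible. Let $S_0=d^2H_0$. By \eqref{eq:linear}, for a
fixed vector $u_0$ the curve $\eta(t)=N_t(0)u_0$ satisfies $\dot\eta=S_0J\eta$.
Thus
$$
N_t(0)=e^{tS_0J}N_0(0).
$$
The matrix $N_0(0)$ is invertible, because
$\|S_0M_0(S_0)\|\leq\|S_0\|/(1-\|S_0\|)<1$. The matrix $S_0J$ is conjugate to
$JS_0$, and so is nilpotent by (ii). Hence $p\circ e^{tS_0J}=e^{t\mathcal D}p$
for a nilpotent operator $\mathcal D$ on $\mathcal P_m$. The operator
$\int_0^1e^{t\mathcal D}dt$ is unipotent. Since $L_0$ is its composition with
$p\mapsto p\circ N_0(0)$, the claim follows.

Thus $L_w$ is invertible for $w$ near $0$. Setting $p_w=L_w^{-1}e_w$ in
\eqref{eq:linearized}, we get \eqref{eq:goal}. This proves Proposition
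\ref{prop:flow}. \qed

\section{Proof of Theorem \ref{thm:unstable}}
\label{sec:unstable}

As in \cite{MS}, a periodic orbit of long period in one plane serves as a
clock. Once per period it triggers a small kick in a second plane, and the
kicks add up.

\subsection{The integrable model}
\label{sec:model}
On $\R^2$, let $r=\pi|z|^2$ be the action variable and let $\theta\in\R/\Z$ be
the clockwise angle. Write $\chi_K^t=\psi_{-K}^t$. In these coordinates the
flow $\chi_K^t$ is given by $\dot\theta=\partial_rK$ and
$\dot r=-\partial_\theta K$. Set
$$
T=\chi^1_{r^2/2},\qquad T(\theta,r)=(\theta+r,\,r).
$$
Suppose that a symplectic germ on $\R^{2n}$ has the same Taylor series as
$T\times\dots\times T$. Then its linear part is the identity, and its generating
function is $-\frac12\sum r_i^2+O(|z|^6)$. Hence $0$ is a symplectically
degenerate maximum.

It is enough to construct a flat perturbation of $T\times T$ with the required
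exit times. For $n>2$ we then take the product with further copies of $T$.

\subsection{The clock}
Let $\alpha\geq6$ and $\beta\geq\alpha$ be integers, to be specified later. For
a large integer $m$, set
$$
\mu=m^{-\alpha},\qquad q=m^\beta,\qquad \sigma=m^2\sqrt\mu\leq 1/m .
$$
Fix a function $\kappa$ supported in $(3/4,5/4)$ and equal to one on
$[7/8,9/8]$. Let
$$
K=\tfrac12(r-1/m)^2+\mu\,\kappa(mr)\cos(2\pi m\theta),
\qquad T'=\Theta\circ\chi_K^1,
$$
where $\Theta(\theta,r)=(\theta+1/m,\,r)$. The rotation $\Theta$ commutes with
$\chi_K^t$. The map $T'$ preserves the annulus
$\mathcal A_m=\{3/4<mr<5/4\}$ and equals $T$ outside it.

\begin{Lemma}
\label{lemma:clock}
For large $m$, there are a point $b\in\mathcal A_m$ with $(T')^q(b)=b$ and a
function $g$ supported in $\mathcal A_m$ such that $g\equiv1$ near $b$ and
$g\equiv0$ near $(T')^k(b)$ for $0<k<q$. For every $l$, the norm $\|g\|_{C^l}$
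is bounded by a power of $m$ whose exponent depends only on $l$ and $\alpha$.
\end{Lemma}

\begin{proof}
Use the coordinates $X=m\theta\in\R/m\Z$ and $Y=(r-1/m)/\sqrt\mu$, and the time
$m\sqrt\mu\,t$. For large $m$, we have $\kappa(mr)=1$ on $\{|Y|\leq3\}$. In this
region $\chi_K^t$ becomes the pendulum flow
$$
X'=Y,\qquad Y'=2\pi\sin2\pi X,
$$
with energy $Y^2/2+\cos2\pi X$. For $0<Y_0<2$, the orbit through $(1/2,Y_0)$ is
closed and lies in $\{0<X<1,\ |Y|<2\}$. Its period is continuous in $Y_0$ and
tends to infinity as $Y_0\to2$. Since $qm\sqrt\mu$ is large, we can choose
$Y_0\in[\sqrt3,2)$ so that the period equals $qm\sqrt\mu$. Let $b=(1/2,Y_0)$.
Then $b$ has minimal period $q$ for $\chi^t_K$. As $m$ divides $q$, we get
$(T')^q(b)=\Theta^q\chi^q_K(b)=b$.

Let $0<k<q$. The rotation $\Theta$ shifts $X$ by one. Hence, if $m$ does not
divide $k$, the point $(T')^k(b)$ lies outside the strip $0<X<1$. If $m$ divides
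$k$, this point lies on the pendulum orbit of $b$, and the rescaled time
separating it from $b$ is at least $\sigma$ in both directions. The orbit meets
$\{|X-1/2|\leq1/4,\ Y>0\}$ in a single arc, on which
$$
Y^2=Y_0^2-2(1+\cos2\pi X)\geq1 .
$$
So in both cases $(T')^k(b)$ lies outside $\{|X-1/2|<\sigma,\ Y>0\}$.

Fix a function $g_0$ supported in $(-1,1)\times(0,3)$ and equal to one on
$[-1/2,1/2]\times[1,5/2]$. Then $g=g_0\big((X-1/2)/\sigma,\,Y\big)$ has the
required properties.
\end{proof}

\subsection{The drift}
We place the clock in the second factor of $\R^2\times\R^2$. On the first factor
consider
$$
V=-\frac1{2\pi}\,\kappa_0(mr_1)\,\kappa_1(r_1)\sin2\pi\theta_1 .
$$
Here $\kappa_0$ vanishes on $(-\infty,1/4]$ and equals one on $[1/2,\infty)$,
while $\kappa_1$ equals one on $(-\infty,2]$ and vanishes on $[3,\infty)$. On the
segment $\{\theta_1=0,\ 1/m\leq r_1\leq2\}$, the flow $\chi_V^t$ satisfies
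$\dot\theta_1=0$ and $\dot r_1=1$. Let $V\otimes g$ denote the product of $V$ on
the first factor and $g$ on the second, and define
$$
\varphi_m=\chi^1_{(V\otimes g)/q}\circ(T\times T').
$$
This map preserves $\R^2\times\mathcal A_m$ and equals $T\times T$ outside this
set.

By Lemma \ref{lemma:clock}, the map $\chi^1_{(V\otimes g)/q}$ is the identity on
$\R^2\times\{(T')^k(b)\}$ for $0<k<q$. On $\R^2\times\{b\}$ it equals
$\chi_V^{1/q}\times\id$. Moreover, $T^q$ fixes every point with
$r_1\in q^{-1}\Z$. Hence, for $r_1\in q^{-1}\Z\cap[1/m,1]$,
$$
\varphi_m^q\big((0,r_1),\,b\big)=\big((0,r_1+1/q),\,b\big).
$$
It follows that the point $\zeta_m=((0,1/m),\,b)$ leaves the polydisc
$U=\{r_1<1,\ r_2<1\}$ after at most $q^2$ iterations. Since
$|\zeta_m|^2\leq 9/(4\pi m)<1/m$, its exit time under $\varphi_m$ satisfies
\begin{equation}
\label{eq:exit}
\tau_U(\zeta_m)\leq m^{2\beta}\leq|\zeta_m|^{-4\beta}.
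\end{equation}

\subsection{Choice of the parameters}
Fix $j\geq1$. First choose $\alpha=\alpha_j$ so large that the $C^{j+1}$-norm of
$\mu\,\kappa(mr)\cos(2\pi m\theta)$ tends to zero as $m\to\infty$. By Lemma
\ref{lemma:clock}, we can next choose $\beta=\beta_j\geq\alpha_j$ so that the
$C^{j+1}$-norm of $(V\otimes g)/q$ tends to zero as well. Then
$\varphi_m\to T\times T$ in $C^j$ on the invariant polydisc
$\{r_1\leq4,\ r_2\leq4\}$. Finally, choose $m=m_j$ so large that
\begin{itemize}
\item $\|\varphi_{m_j}-T\times T\|_{C^j}\leq2^{-j}$ on this polydisc;
\item $m_j>2m_{j-1}$ when $j>1$, so that the annuli $\mathcal A_{m_j}$ are
disjoint;
\item $\nu\geq4\beta_j$ on $(0,m_j^{-1/2}]$.
\end{itemize}
Set
$$
\varphi=T\times T+\sum_{j\geq1}\big(\varphi_{m_j}-T\times T\big).
$$
The series converges in every $C^l$-norm, and each term vanishes near
$\R^2\times\{0\}$. Thus $\varphi$ is smooth and has the same Taylor series at
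$0$ as $T\times T$. It equals $\varphi_{m_j}$ on $\R^2\times\mathcal A_{m_j}$ and
$T\times T$ elsewhere. Hence it is symplectic off $\R^2\times\{0\}$, and
everywhere by continuity.

By Section \ref{sec:model}, the origin is a symplectically degenerate maximum of
$\varphi$. By \eqref{eq:exit}, the points $z_j=\zeta_{m_j}\to0$ satisfy
$\tau_U(z_j)\leq|z_j|^{-\nu(|z_j|)}$. This proves Theorem \ref{thm:unstable}.
\qed

\end{document}
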